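\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,enumerate}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\newcommand{\bA}{\mathbf{A}}\newcommand{\bG}{\mathbf{G}}\newcommand{\bP}{\mathbf{P}}
\newcommand{\bQ}{\mathbf{Q}}\newcommand{\bR}{\mathbf{R}}\newcommand{\bZ}{\mathbf{Z}}
\newcommand{\cE}{\mathcal{E}}\newcommand{\cF}{\mathcal{F}}\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}\newcommand{\cM}{\mathcal{M}}\newcommand{\cO}{\mathcal{O}}
\newcommand{\cU}{\mathcal{U}}\newcommand{\cV}{\mathcal{V}}\newcommand{\cX}{\mathcal{X}}
\newcommand{\rH}{\mathrm{H}}\newcommand{\RG}{\mathrm{R}\Gamma}\newcommand{\nn}{\mathsf{n}}
\newcommand{\bmu}{\boldsymbol{\mu}}\newcommand{\SL}{\mathbf{SL}}\newcommand{\GL}{\mathbf{GL}}
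\DeclareMathOperator{\Sel}{Sel}\DeclareMathOperator{\Pic}{Pic}\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\Lie}{Lie}\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Res}{Res}
\newcommand{\df}[1]{{\bf\textsf{#1}}}

\title[$\mathrm{E}_8$-bundles and genus $2$ curves]{$\mathrm{E}_8$-bundles and $3$-Selmer groups of genus $2$ curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Trivectors in nine variables give the average size of the $3$-Selmer group for genus $2$ curves with a rational Weierstrass point. We remove the Weierstrass point. For every non-square integer $a$, the $3$-Selmer groups of the Jacobians of the curves $y^2=ax^6+\cdots$ have average size at most $4$, once a set of density zero is omitted, and the average rank is at most $7/6$. For square $a$ the bounds are $12$ and $13/6$. The proof counts integral points on a moduli stack of $\mathrm{E}_8$-bundles in place of orbits in a representation.
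\end{abstract}

\maketitle

\section{Introduction}

We start from the work of Rains and Sam \cite{RS}. They identified the stable orbits in $\bP(\bigwedge^3 k^9)$ with triples consisting of a genus $2$ curve, a rational Weierstrass point, and a suitable $3$-covering of the Jacobian. Over a global field every $3$-Selmer element occurs, and they proposed using this to average $3$-Selmer groups. Romano and Thorne \cite{RT}, working with the $\bZ/3$-grading of $\mathrm{E}_8$, then proved that the average over $\bQ$ is $4$. The Weierstrass point is built into the invariants of the representation. A typical genus $2$ curve has no rational Weierstrass point, and we know of no representation that does the same job without one.

Fix an integer $a\neq0$. Put $e_a=3$ if $a$ is a square and $e_a=1$ otherwise. Consider the curves
\[
C_f\colon\ y^2=f(x)=ax^6+c_2x^4+c_3x^3+c_4x^2+c_5x+c_6,\qquad c_i\in\bZ,
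\]
with Jacobians $J_f$. Every genus $2$ curve over $\bQ$ has this form for some $a$. Call $f$ \df{minimal} if no prime $p$ has $p^i\mid c_i$ for all $i$. Let $\cF(X)$ be the set of minimal $f$ with discriminant $\Delta(f)\ne0$ and height $H(f)=\max|c_i|^{1/i}<X$. The Galois module $J_f[3]$ is irreducible for $100\%$ of these $f$.

\begin{theorem}\label{thm:main}
For every integer $a\ne0$,
\[
\limsup_{X\to\infty}\frac1{\#\cF(X)}\sum_{\substack{f\in\cF(X)\\ J_f[3]\text{ irreducible}}}\#\Sel_3(J_f)\le4e_a .
\]
\end{theorem}

\begin{corollary}\label{cor:rank}
If $a$ is not a square, the average rank of $J_f(\bQ)$ over all $f\in\cF(X)$ has limit superior at most $7/6$, and the $f$ of rank at most $1$ have lower density at least $5/8$. If $a$ is a square, the bound for the average rank is $13/6$.
\end{corollary}

The constants $4$ and $12$ are those predicted by Poonen and Rains \cite{PR}, allowing for the rational points at infinity when $a$ is a square. For $a=1$, the $2$-descent of Shankar and Wang \cite{SW} bounds the average rank by $5/2$; see \cite{Sw} for $2$-descent with other leading coefficients. We know of no earlier bound for the average of $\#\Sel_3$ in any of these families. We do not prove the matching lower bound, and our estimates are not uniform in $a$.

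Our substitute for $\bigwedge^3(9)$ is the stack $\cX$ of $\bmu_3$-equivariant $\mathrm{E}_8$-bundles on the elliptic curve $y^2=z^3+a$. (Trivectors are the analogous bundles on the cuspidal cubic $a=0$.) Selmer elements give integral points of $\cX$, but there is no lattice in which to count them. Instead:
\begin{itemize}
\item Modifying a bundle at one point leads to a stack with a dense orbit, whose integral points are counted by a mass formula.
\item A reduction procedure in the affine building transfers that count to $\cX$, with a loss of $X^\epsilon$, provided each point is weighted by the number of its short Higgs fields.
\item Short Higgs fields are nilpotent. This gives a power saving in the cusp, apart from the obvious Selmer classes, with no case analysis. Outside the cusp the sharp constant comes from effective equidistribution \cite{EMMV}.
\end{itemize}

Several ideas are borrowed. The dictionary between del Pezzo surfaces and $\mathrm{E}_8$-bundles is from \cite{FMW,FM}. The description of $J_f[3]$ by the $\mathrm{E}_8$ lattice and the construction of integral points by purity follow \cite{RT}. Lemma~\ref{lem:special} is Ginzburg's isotropy argument \cite{Gi}. Averaging over metrics is Bhargava's device \cite{BhS}, and our normalizations follow \cite{Pe,BR}. The reduction procedure combines Gauss reduction with the numbers game \cite{Mo}.

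The paper is arranged as follows. The stacks are introduced in \S\ref{sec:prelim} and related to $3$-descent in \S\ref{sec:param}. The weighted count is in \S\ref{sec:weights}, the cusp in \S\ref{sec:cusp}, and the main term in \S\ref{sec:main}. We prove Theorem~\ref{thm:main} in \S\ref{sec:together} and Corollary~\ref{cor:rank} in \S\ref{sec:complements}.

\subsection{Notation}
$G$ is the split group of type $\mathrm{E}_8$, with maximal torus $T$, root lattice $\Lambda$ and Weyl group $W$. The simple roots $\alpha_1,\dots,\alpha_8$ are numbered as in Bourbaki, and $\alpha_0$ is the lowest root. We write $\theta\colon\bmu_3\to G$ for the restriction of the fundamental coweight $\varpi_2^\vee$. Its centralizer is $L=\SL_9/\bmu_3$.

$B$ is the affine space of the polynomials $f$, with $\bG_m$ acting on $c_i$ with weight $i$, and $B^\circ=\{\Delta\ne0\}$. The adeles of $\bQ$ are $\bA$. Implied constants may depend on $a$ and on fixed auxiliary choices, but not on the heights $X,Z$ or on the point being counted.

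\section{Moduli preliminaries}\label{sec:prelim}

\subsection{Stacks of bundles}
Let $E$ be the curve $y^2=z^3+a$, with origin $o$. The group $\bmu_6=\bmu_3\times\{\pm1\}$ acts by scaling $z$ and $y$. The map $y\colon E\to\bP^1$ is the quotient by $\bmu_3$, branched over $\infty$ and $\pm\sqrt a$.

Let $\cX$ be the stack over $\bZ[1/6a]$ of $\bmu_3$-equivariant $G$-bundles on $E$ such that $\bmu_3$ acts by a conjugate of $\theta$ at each fixed point. It is smooth, with canonical bundle $K=\det\RG(E,\ad)^{\bmu_3}$. The fiber at $o$ defines an $L$-torsor. A point of $\cX$ over a field is \df{split} if this torsor is trivial.

Equivalently, $\cX$ classifies parahoric bundles on $\bP^1$ of type $\mathrm{A}_8$ at the three branch points \cite{BS}. Varying the parahoric at $\infty$ alone gives stacks $\cX_J$ for $J\subsetneq\{0,\dots,8\}$, with flag bundles $\cX_J\to\cX_{J'}$ for $J\subset J'$. For $\cX$ itself, $J$ omits only $2$. We also name:
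\begin{itemize}
\item $\cX_I$, the Iwahori stack, where $J=\varnothing$;
\item $\cX_h$, the hyperspecial stack, where $J$ omits only $0$;
\item $\cX'$, where $J$ omits $0$ and $2$. It has fibers $\bP^8$ over $\cX$ and $G/P$ over $\cX_h$, where $P$ is the maximal parabolic of $\alpha_2$.
\end{itemize}

Let $\Gamma=\GL_{248}(\bQ[y]/y^n)$. Given a quasi-compact open substack of $\cX_J$, let $Y_J$ classify its objects together with a basis of the adjoint bundle modulo $y^n$. For large $n$ this is a smooth quasi-projective variety, and $[Y_J/\Gamma]$ is the given substack. We write $Y,Y_I,Y_h,Y'$ in the four cases above. The projections lift to $\Gamma$-equivariant maps; when we use one, we take its source to be the full preimage of its target. The group $\Gamma$ is unimodular and has no nontrivial torsors over local rings. A fixed invariant volume form on $\Gamma$ identifies the canonical bundles of $\cX_J$ and $Y_J$.

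For $b\in Y_J$, let $N_b\subset T_b^*Y_J$ be the conormal space to the orbit. By Serre duality, its elements are the \df{Higgs fields} of $b$. For $b\in Y$ we have $N_b=\rH^0(E,\ad\otimes\Omega_E)^{\bmu_3}$. Adding a flag $F$ in the $L$-torsor allows a simple pole at $o$, with residue in the cotangent space of the flag variety at $F$.

\subsection{The hyperspecial stack}

\begin{lemma}\label{lem:football}
\begin{enumerate}[\rm(a)]
\item Geometrically, $Y_h$ is a finite union of orbits with connected stabilizers. There is a dense orbit $Y_h^\circ$ and a unique orbit $D^\circ$ of codimension $1$, with closure $D$. All Higgs fields on $Y_h$ are nilpotent.
\item The stabilizer $S$ of a point of $Y_h^\circ(\bQ)$ is a form of $L$, and $\#\Pic S\le e_a$.
\item The square of the canonical bundle of $\cX_h$ is $\cO(-40D)$.
\item Let $p$ be large, and let $u\in Y_h(\bZ_p)\cap Y_h^\circ(\bQ_p)$ reduce into $D^\circ$. Evaluation at $\infty$ embeds $\Lie S$ in the generic fiber of the lattice $\ad(u)_\infty$, and the Killing form is not unimodular on $\Lie S\cap\ad(u)_\infty$.
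\end{enumerate}
\end{lemma}

\begin{proof}
Geometric points of $\cX_h$ are $\bmu_3$-equivariant bundles on the cyclic cover $\bP^1\to\bP^1$ branched at $\pm\sqrt a$. These reduce to $T$ \cite{MT}. By the Birkhoff decomposition they are indexed by double cosets of the Weyl group of $L$ in the affine Weyl group, and the codimension is the length of the shortest representative. This gives the orbits, the dense one being the trivial bundle with the action $\theta$. The reductive part of a stabilizer is the centralizer of a semisimple element in a Levi subgroup of $G$. It is connected because $G$ is simply connected. The coefficients of the characteristic polynomial of a Higgs field are pluricanonical forms on $\bP^1$, so they vanish. This proves (a).

Inertia at the two branch points gives mutually inverse identifications of the center of $S$ with $\bmu_3$. So $S$ is an outer form when $a$ is not a square. As $\Pic S$ is the group of rational characters of the fundamental group of $S$, (b) follows.

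Choose a root subgroup $\SL_2\subset G$ whose root $\beta$ is a weight of $\bigwedge^3(9)$ or its dual, so that $\theta$ acts on its $\bP^1$ as the covering group. Consider the extensions $0\to\cO(-1)\to\cV\to\cO(1)\to0$ with class $q$ times the Euler class. They induce a family in $\cX_h$ which lies in the dense orbit for $q\ne0$, and
\[
\ad=\mathfrak{sl}(\cV)\oplus\cV^{\oplus56}\oplus\cO^{\oplus133}.
\]
Near $q=0$, the module $\rH^1(\ad)$ has length $1$, so the family is a transversal slice to $D^\circ$.

The determinant pairing on $\rH^0(\cV)$ takes the value $q$ on a basis, and $\rH^0(\mathfrak{sl}(\cV))=\mathrm{Sym}^2\rH^0(\cV)$. The first summand contributes a line to the $\bmu_3$-invariants. The second contributes the $36$ roots of $L$ which pair to $\pm1$ with $\beta^\vee$. So the Killing form on $\rH^0(\ad)^{\bmu_3}$ has discriminant $q^{2+36}$ up to a unit. On the dense orbit the Killing form trivializes the square of the canonical bundle. This trivialization therefore has a pole of order $38+2$ along $D$, which is (c).

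In (d), $u$ is pulled back from this family after an unramified extension. The summands of $\ad$ on the special fiber have degree at most $2$, and $\infty$ has three preimages. So $\rH^0(\ad)^{\bmu_3}$ is saturated in $\ad(u)_\infty$, and the same discriminant computation applies.
\end{proof}

Let $\cM$ be the line bundle on $\cX'$ given by $\varpi_2$, ample relative to $\cX_h$. The roots with $\alpha_2$-coefficient $1,2,3$ sum to $7\varpi_2,7\varpi_2,3\varpi_2$. Hence $\det T_{\cX'/\cX_h}=\cM^{17}$ and $\det T_{\cX'/\cX}=\cM^{-3}$. On $\cX'$ we get, modulo torsion,
\begin{equation}\label{eq:K}
-K=20(D+\cM).
\end{equation}
Since $\Pic(\cX_h)_\bQ$ is spanned by $D$, both $\Pic(\cX_h)_\bQ$ and $\Pic(\cX)_\bQ$ are spanned by the canonical class. Lemma~\ref{lem:football} also shows that $\cX$ is irreducible.

\section{Parametrizing $3$-coverings by bundles}\label{sec:param}

\begin{proposition}\label{prop:gerbe}
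There is a dense open substack $\cX^\circ\subset\cX_\bQ$ which is a gerbe over $[B^\circ/\bG_m]$ with band $J[3]$ and with a section $\kappa$. So the $k$-points over $f\in B^\circ(k)$ are the twists of $\kappa(f)$ by classes in $\rH^1(k,J_f[3])$. Moreover:
\begin{enumerate}[\rm(a)]
\item Higgs fields of points of $\cX^\circ$ are semisimple;
\item $J_f[3]$ fixes no proper flag in the $L$-torsor at $o$;
\item $\kappa(f)$ is split.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $\mathsf S_f\subset\bP(1,1,2,3)$ be the del Pezzo surface $y^2=z^3+w^6f(x/w)$. It contains $E$ as the anticanonical curve $w=0$. It is smooth for $f\in B^\circ$, and has only rational double points for $f\in B\setminus0$.

We use the Torelli theorem for such pairs \cite[\S4]{FMW}, \cite{FM}. Restricting classes in $K_{\mathsf S}^\perp\cong\Lambda$ to $E$ identifies the stack of smooth degree $1$ del Pezzo surfaces containing $(E,o)$ with $[\Hom(\Lambda,E)^{\rm reg}/W]$. Here ``reg'' means that no root is killed. This extends to an isomorphism of the weighted projective space of surfaces with rational double points onto $\Hom(\Lambda,E)/W$.

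The action of $\bmu_3$ on $z$ has quotient $\bP(1,1,3)$, so it fixes no nonzero vector of $\Lambda$. Let $W_0$ be its centralizer in $W$, and let $A=\Hom_{\bmu_3}(\Lambda,E)\cong E^4$. Then
\begin{equation}\label{eq:torelli}
[B^\circ/\bG_m]\cong[A^{\rm reg}/W_0],\qquad (B\setminus0)/\bG_m\cong A/W_0 .
\end{equation}
Indeed, the first map is an open immersion by Torelli and a dimension count, and the second is finite and birational with normal target.

Let $\cX^\circ$ consist of the equivariant bundles induced from a $T$-bundle in $\Hom(\Lambda,E)^{\rm reg}$, with $\bmu_3$ acting on $\Lambda$ without fixed vectors. These are open conditions. Lifts of a generator of $\bmu_3$ to the normalizer of $T$ are all $T$-conjugate and have the type of $\theta$ \cite[\S2]{RT}. So $\cX^\circ$ is a gerbe over $[A^{\rm reg}/W_0]$, with band $T^{\bmu_3}$, the Cartier dual of the coinvariants $\Lambda_{\bmu_3}$.

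Restriction to the fixed curve $C_f=\{z=0\}$ gives a map $\Lambda_{\bmu_3}\to J_f[3]$ between groups of order $81$. Every nonzero class is represented by a root $e+K_{\mathsf S}$, with $e$ an exceptional curve \cite[\S2]{RT}. Since $e$ maps isomorphically to the $x$-line, $e\cap C_f$ is not a canonical divisor. So the map is bijective, and the Weil pairing identifies the band with $J[3]$.

Now extend the action on $\Lambda$ to $\bmu_6$, with $-1$ acting as $-1$. If $\gamma$ generates $\bmu_6$, then $1-\gamma$ is an automorphism of $\Lambda$. So the lifts of $\gamma$ to the bundle are all $T$-conjugate, have order $6$, and have trivial centralizer in $T$. These $\bmu_6$-equivariant bundles thus form a stack isomorphic to $[B^\circ/\bG_m]$. This defines $\kappa$ over $\bQ$.

The adjoint bundle is the sum of $\Lie T$ and nontrivial line bundles of degree $0$, which gives (a). The Lie algebra of $L$ is the sum of $80$ lines, one for each $\bmu_3$-orbit of roots, on which $J[3]$ acts by its $80$ nontrivial characters. An invariant flag would give an invariant idempotent, so (b) holds.

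The element $-1\in\bmu_6$ preserves none of these lines. So it has trace $0$ on $\mathfrak{sl}_9$, and its eigenspaces on the standard representation have dimensions $4$ and $5$. The degree $9$ algebra attached to the $L$-torsor of $\kappa(f)$ therefore has index dividing $4$, and is split. As $\SL_9$ has no nontrivial torsors, (c) follows.
\end{proof}

\begin{lemma}\label{lem:node}
The map $\cX^\circ\to[B/\bG_m]$ extends to an \'etale map on an open substack $\cX^1$ of semistable bundles, with the following property. Let $R$ be a discrete valuation ring, and let $f\in B(R)$ send the closed point to the generic point of $\{\Delta=0\}\subset B_\bQ$, with $\Delta(f)$ a uniformizer. Then any twist of $\kappa(f)$ by a class which dies over the strict henselization extends to a point of $\cX^1(R)$.
\end{lemma}

\begin{proof}
By \eqref{eq:torelli}, the discriminant corresponds to the conjugate divisors $\{u(\alpha)=0\}$ in $A$, along which the quotient map has ramification index $3$. Take a general $u$ on one of them. The $G$-bundle induced from $u$ has as automorphism group a Levi subgroup $M$ with derived group $\SL_3$, on which $\bmu_3$ acts by a Coxeter element.

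Near this bundle $\cX$ has a Luna chart \cite{AHR}, compatible with $T$-bundles (compare \cite{LN}). It is the quotient by $M^{\bmu_3}$ of
\[
(\Lie M\otimes\rH^1(E,\cO))^{\bmu_3}=\mathfrak z\oplus\{(x_1,x_2,x_3)\}.
\]
Here $\mathfrak z$ has dimension $3$ and trivial action. The $x_i$ are root coordinates for the torus $\SL_3^{\bmu_3}$, and $\Delta$ is a unit times $x_1x_2x_3$. The group $T^{\bmu_3}$ permutes the $x_i$ cyclically through the character $\alpha$, and the kernel, of order $27$, is central in $M$.

Obtain $\cX^1$ by adding to $\cX^\circ$ the bundles in these charts with at most one $x_i$ zero. They are the ones with finite automorphism group, so $\cX^1$ is defined over $\bQ$. The chart shows that it is \'etale over $[B/\bG_m]$.

Suppose first that $R$ is strictly henselian. All points of $\cX^1(R)$ over $f$ are isomorphic to the one with $x_2=x_3=1$. This point has at least $27$ automorphisms. Inertia acts on $J_f[3]$ by a transvection, so these are all the automorphisms of its generic fiber. Thus exactly one class in $\rH^1(\operatorname{Frac}R,J_f[3])$ extends, and the extension is unique up to unique isomorphism. Pullback by $-1\in\bmu_6$ preserves $\cX^1$, fixes $\kappa$, and acts on this group of odd order by $-1$. So the class that extends is $0$. The general case follows by descent.
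\end{proof}

Contracting $dc_2\wedge\dots\wedge dc_6$ with the Euler vector field gives a generator $\omega_f$ of $K$ at every point of $\cX^1$ over $f$. It has weight $20$ in $f$.

Let $\mathfrak d$ be the divisorial part of $\cX\setminus\cX^\circ$. On $\cX^1$, the bundles $\cO(\mathfrak d)$ and $K^{-1}$ come from the characters of weights $30$ and $20$. They are not torsion there, because the units on $B^\circ$ are multiples of powers of $\Delta$. As $\Pic(\cX)_\bQ$ has dimension $1$,
\begin{equation}\label{eq:delta}
\text{a positive power of $K^{-1}$ has a section with zero set $\mathfrak d$.}
\end{equation}

A $k$-point of $\cX^\circ$ over $f$ is \df{soluble} if its class lies in the image of $J_f(k)$.

\begin{proposition}\label{prop:integral}
There are an integer $N$ and a quasi-compact open substack $\cU\subset\cX$ over $\bZ[1/N]$, with frame space $Y$, such that:
\begin{enumerate}[\rm(a)]
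\item soluble points are split;
\item if $p\nmid N$ and $f\in B(\bZ_p)$ is minimal, every soluble $\bQ_p$-point over $f$ extends to a point of $\cU(\bZ_p)$ at which $\omega_f$ is integral;
\item for any place $v$, as $f$ ranges over a compact subset of $B(\bQ_v)\setminus0$, the pairs $(b,\omega_f)$ with $b$ soluble have representatives in a compact subset of the total space of $K$ over $Y(\bQ_v)$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $\cH\to B$ be the relative Hilbert scheme of length $2$ subschemes of the curves $C_f$. It is projective over $B$, with fibers of dimension $2$, and its total space is smooth. To check smoothness at a subscheme meeting a singular point, vary $c_5$ and $c_6$. For a vertical tangent vector, vary $c_6$ and the $y$-coordinate of the point.

Every point of $J_f(k)$ has the form $\xi-K_{C_f}$ with $\xi\in\cH(k)$. Twisting $\kappa$ by the Kummer class of this tautological point gives a map from $\{\Delta\ne0\}\subset\cH$ to $\cX^\circ$ which reaches all soluble points. At the generic point of $\{\Delta=0\}$, $\xi$ lies in the smooth locus of an irreducible nodal curve, so the Kummer class dies over the strict henselization. By Lemma~\ref{lem:node} the map extends to $\cH^1\to\cX^1$, where $\cH\setminus\cH^1$ has codimension at least $2$.

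Mumford's coordinates ($f\equiv V^2\bmod U$, with $U$ monic quadratic and $V$ linear) give a dense affine space in $\cH$. So the Brauer class of the $L$-torsor on $\cH^1$ is constant. It vanishes at canonical divisors by Proposition~\ref{prop:gerbe}(c). This proves (a).

Choose $241$ distinct nontrivial torsion line bundles $\lambda_j$ on $E$, defined over a number field. The determinant of $\RG(E,\ad\otimes\lambda_j)$ vanishes at a semistable bundle exactly when its $T$-bundle sends some root to $\lambda_j^{-1}$. On $\cX^1$ its divisor is therefore pulled back from a homogeneous polynomial $\vartheta_j$ on $B$. By \eqref{eq:torelli}, the only common zero of the $\vartheta_j$ is the origin. Spread all this out over $\bZ[1/N]$, with the number field unramified outside $N$. By the Nullstellensatz, $\min_jv_p(\vartheta_j(f))$ is bounded for minimal $f$, uniformly in $p\nmid N$.

Now let $R$ be a discrete valuation ring over $\bZ[1/N]$, and take a point of $\cH(R)$ with $\Delta\ne0$. Work in the regular local ring of $\cH_R$ at its closed point. By prime avoidance, we can cut by regular parameters vanishing on our section until we reach a regular local scheme $\mathsf T$ of dimension $2$ whose punctured spectrum maps to $\cH^1$. Thus we have an equivariant $G$-bundle on $E\times\mathsf T$ away from the closed fiber. Let $\cG$ be the reflexive extension of its adjoint bundle.

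We use that $G$-bundles extend over the closed point of a regular local scheme of dimension $2$ \cite[Th\'eor\`eme 6.13]{CTS}. So our bundle extends over the generic point of the closed fiber. Its restriction to $E_R$ is then defined off a finite set, and extends again, to a point $\cE\in\cX(R)$. Since $\cG$ is reflexive, $\cG|_{E_R}$ is a subsheaf of $\ad\cE$ of finite colength.

By Hartogs' theorem on $\mathsf T$, the form $\omega_f$ extends to a section of $\det\RG(\cG)^{\bmu_3}$, and the divisor of $\RG(\cG\otimes\lambda_j)$ is that of $\vartheta_j(f)$. Restricting to $R$ and enlarging $\cG|_{E_R}$ to $\ad\cE$, we find that $\omega_f$ is integral at $\cE$ and that
\[
\operatorname{length}\rH^1(E_R,\ad\cE\otimes\lambda_j)\le v(\vartheta_j(f)).
\]
A bound on one of these lengths confines $\cE$ to a quasi-compact open substack $\cU$. As $\cH$ is proper over $B$, this proves (b).

The parameters in (c) lie in a compact subset of $\cH(\bQ_v)$, and the size of the smallest representative is controlled by a semialgebraic condition. If (c) failed, curve selection \cite{DD} would give an analytic arc in $\cH(\bQ_v)$, with $f(0)\neq0$ and $\Delta\not\equiv0$, along which all representatives leave every compact set. The construction above, applied to the ring $R$ of convergent power series over $\bQ_v$, gives representatives that converge. This is a contradiction.
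\end{proof}

\section{A weighted count}\label{sec:weights}

\subsection{Arithmetic points}
Let $\Sigma_0$ be a finite set of places, containing $\infty$ and the primes dividing $N$, outside which the finitely many varieties, bundles and maps in use have good models. A \df{window} in $Y_J$ is a compact set $\Omega=\prod\Omega_v$ with $\Omega_p=Y_J(\bZ_p)$ for almost all $p$. An \df{arithmetic point} is a pair $(b,g)\in Y_J(\bQ)\times\Gamma(\bA)$ with $g^{-1}b\in\Omega$. The group $\Gamma(\bQ)$ acts on these pairs.

Give each equivariant vector bundle $\cV$ the model norms outside $\Sigma_0$ and smooth norms at $\Sigma_0$. At an arithmetic point, $\cV_b$ has the norms $\|g_v^{-1}\cdot\|$. For a line, put $\deg=-\sum_v\log\|e\|_v$, where $e\ne0$ is rational. In general put $\deg V=\deg\det V$. Up to bounded changes of norm, $\cV_b$ is a Euclidean lattice. Let $\nn(V)$ be the number of its vectors of length at most $1$. By the geometry of numbers, bounded changes of norm alter $\nn$ by bounded factors, and
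\[
\nn(V)\asymp e^{\deg V}\nn(V^*),\qquad \nn(V')\le\nn(V)\ll\nn(V')\,\nn(V/V')\quad(V'\subset V).
\]

Put $t=t(b,g)=\deg T_bY_J$, and define the \df{weight}
\[
w(b,g)=e^{-t}/\nn(N_b).
\]
We often drop $g$ from the notation. If $\pi$ is one of our flag bundles, with relative tangent bundle $T_\pi$, then $N_{\pi b}\subset N_b$ and $N_b/N_{\pi b}\subset T_\pi^*$. Hence
\begin{equation}\label{eq:monotone}
e^{\deg T_\pi}\,w(b)\ll w(\pi b)\ll\nn(T_\pi)\,w(b).
\end{equation}

For $Z\ge2$, call $(b,g)$ \df{$(A,Z)$-bounded} if $|t|\le A\log Z$ and $\Gamma(\bQ)g$ meets $\Gamma(\bR)\Gamma(\hat\bZ)$ in an element whose real component and its inverse have entries at most $Z^A$. Write $Y^\circ\subset Y$ for the preimage of $\cX^\circ$.

\begin{lemma}\label{lem:liouville}
Let $(b,g)$ be an arithmetic point with $b\in Y^\circ$ and $t\le\log Z$. Then $t\ge-O(1)$. For any vector bundle $\cV$ on $\cU$, the nonzero vectors of $\cV_b$ have length $\gg Z^{-A}$, where $A$ depends only on $\cV$. In particular, $(b,g)$ is $(O(1),Z)$-bounded.
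\end{lemma}

\begin{proof}
The first claim is the product formula for the section \eqref{eq:delta}. The stack $\cX^\circ$ has finite stabilizers and affine coarse space. So there are sections of some $\mathrm{Sym}^d\cV^*$ on $\cX^\circ$ whose common zero locus is the zero section of $\cV$. They extend to $\cU$ after multiplication by a power of the section \eqref{eq:delta}, and the product formula gives the second claim. For the last, apply this to the fiber of $\ad$ at $y=0$ and to its dual, and use reduction theory for $\Gamma$.
\end{proof}

\subsection{The mass formula}
We normalize $dg$ so that $\Gamma(\bZ_p)$ has volume $1$ outside a specified finite set of places, and use the fixed volume form at the places in that set.

Let $\Upsilon\subset Y_h$ be an orbit, and let $b_0\in\Upsilon(\bQ)$ have stabilizer $S$. For $u\in\Gamma(\bA)b_0$ choose $g_u$ with $g_u^{-1}b_0=u$. For a nonnegative function $\Psi$ on $S(\bQ)\backslash\Gamma(\bA)$, Fubini's theorem at each place gives
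\begin{equation}\label{eq:unfold}
\int_{S(\bQ)\backslash\Gamma(\bA)}e^{-\deg T\Upsilon}\,\Psi(g)\,dg=\int_{\Gamma(\bA)b_0}\int_{S(\bQ)\backslash S(\bA)}\Psi(sg_u)\,ds\,d\mu(u).
\end{equation}
Here $ds$ is the right-invariant Tamagawa measure. The measure $\mu$ is the product of the measures induced on $\Upsilon(\bQ_v)$ by the norms, adjusted by the normalizing factors for $\Gamma$ and $S$. By Lang's theorem, $\mu_p(\Upsilon(\bZ_p))=1+O(p^{-2})$.

We also use the formula $\tau(S)\cdot\#\ker^1(\bQ,S)=\#\Pic S$ for the Tamagawa number of a connected group \cite{Sa,Ko}. It implies, as in \cite{BR}:
\begin{equation}\label{eq:tamagawa}
\text{the sum of $\tau(S)$ over the rational orbits in one adelic orbit is at most $\#\Pic S$.}
\end{equation}

\begin{proposition}\label{prop:base}
For any window in $Y_h$ and any $A$, summing over $(A,Z)$-bounded arithmetic points,
\[
\int_{\Gamma(\bQ)\backslash\Gamma(\bA)}\sum_b w(b,g)\,dg\ll(\log Z)^{O(1)}.
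\]
\end{proposition}

\begin{proof}
It suffices to treat one orbit $\Upsilon$. Since $\nn(N_b)\gg e^{\deg N_b}$, we have $w\ll e^{-\deg T\Upsilon}$, so we may use \eqref{eq:unfold}.

An equivariant ample bundle on $Y_h$ is rationally a multiple of the canonical bundle. So after translation by $\Gamma(\bQ)$, a bounded point has $g$ as in the definition and $b$ of naive height $Z^{O(1)}$. This has two consequences.

First, the product of the primes with $g_p^{-1}b\notin\Upsilon(\bZ_p)$ is at most $Z^{O(1)}$. The part of $Y_h(\bZ_p)\cap\Upsilon(\bQ_p)$ outside $\Upsilon(\bZ_p)$ has measure $O(1/p)$. Indeed, it meets $O(p^{\dim\Upsilon-1})$ residue discs, and a variety of bounded degree has measure $O(p^{-\dim\Upsilon})$ in each \cite[\S3]{Se1}. The measure at each exceptional place is finite. So the relevant $u$ have total measure
\[
\ll\sum_{m\le Z^{O(1)}}C^{\#\{p\mid m\}}/m\ll(\log Z)^{O(1)}.
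\]

Second, the rational characters of $S$ are spanned over $\bQ$ by those on the lines given by finitely many equivariant maps $\Upsilon\to\bP(V)$. These lines have degree $O(\log Z)$ at bounded points, by functoriality of heights. So for fixed $u$, each $\log|\chi(s)|$ is confined to an interval of length $O(\log Z)$. The inner integral in \eqref{eq:unfold} is thus $\ll\tau(S)(\log Z)^{8}$. We conclude by \eqref{eq:tamagawa}, since the groups $S$ are inner forms of one another.
\end{proof}

\subsection{Reduction}
Let $\pi_i\colon Y_I\to Y_{\{i\}}$ be the nine $\bP^1$-bundles, and put $r_i=\deg T_{\pi_i}$. The $T$-torsor at $\infty$ has a degree $\nu\in\Hom(\Lambda,\bR)$, normalized so that $r_i=\alpha_i(\nu)+O(1)$ for $0\le i\le8$. The relative tangent bundle of a flag bundle is filtered by lines whose degrees are the values of the corresponding positive roots on $\nu$, up to $O(1)$.

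A fiber of $\pi_i$ is the projective line of a rank $2$ lattice. At a primitive vector $v$ we have $r_i=\log(|v|^2/\text{covolume})+O(1)$. So in each fiber:
\begin{itemize}
\item some point has $r_i\le O(1)$;
\item two distinct points satisfy $r_i+r_i'\ge-O(1)$;
\item for $k\ge0$, at most $O(e^k)$ points have $r_i\le k$.
\end{itemize}
Line bundles of degree $0$ on the fibers descend, so two points of a fiber satisfy
\begin{equation}\label{eq:move}
\nu'=\nu-\tfrac12(r_i-r_i')\alpha_i^\vee+O(1).
\end{equation}

\begin{proposition}\label{prop:iwahori}
Fix $A_0,\epsilon>0$ and a window in $Y_I$, and take the frame order $n$ large enough. For any $A$, summing over the $(A,Z)$-bounded arithmetic points with all $|r_i|\le A_0\log Z$,
\[
\int_{\Gamma(\bQ)\backslash\Gamma(\bA)}\sum_bw(b,g)\,dg\ll Z^\epsilon .
\]
\end{proposition}

\begin{proof}
Fix $g$ and put $\ell=\log Z$. If $r_i\ge0$, a \df{move} at $i$ replaces $b$ by a point $b'$ of its $\pi_i$-fiber with smallest $r_i$. By \eqref{eq:monotone}, $w(b)\ll e^{-r_i}w(b')$. So the points $b$ with $r_i\ll\ell$ which move to a given $b'$ have total weight $O(\ell\,w(b'))$. We have $-r_i-O(1)\le r_i'\le O(1)$, and \eqref{eq:move} gives
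\begin{equation}\label{eq:norm}
\|\nu'\|^2=\|\nu\|^2-\tfrac12(r_i^2-r_i'^2)+O(\ell).
\end{equation}

\emph{Step 1: for each $\delta>0$, a number of moves bounded in terms of $\delta$ and $A_0$ leads to a point with $\alpha_j(\nu)\ge-\delta\ell$ for $1\le j\le8$.}

First consider the ideal case, in which every move has $r_i'=-r_i$ and so reflects $\nu$. Fix the initial $\nu$, and regard moves as wall crossings between alcoves. We may cross a wall if the affine root that is positive on the present side has linear part $\ge0$ on $\nu$. Choose a Weyl chamber $\mathfrak c$ whose closure contains $\nu$, and a special vertex $v$ deep enough in $-\mathfrak c$. Take a minimal gallery to the alcove at $v$ inside $v+\mathfrak c$. Every crossing is permitted, and at the end $\nu$ is dominant. The length of the gallery is at most an absolute constant.

In general, follow this gallery, skipping a move whenever $r_i<0$. Choose $\delta_1$ small compared with $\delta$. If every move made has $r_i+r_i'\le\delta_1\ell$, then $\nu$ stays within $O(\delta_1\ell)$ of its ideal value, and we are done. Otherwise some move lowers $\|\nu\|^2$ by at least $\delta_1^2\ell^2/3$ for large $Z$, by \eqref{eq:norm}, and we start again. This can happen only $O(A_0^2/\delta_1^2)$ times.

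These boundedly many moves stay in a fixed quasi-compact substack and a fixed window, and they change $t$ by $O(\ell)$. We choose $n$ accordingly. At the cost of a power of $\ell$, we may now sum only over points with $\nu$ as in Step 1 and $\|\nu\|\ll\ell$.

\emph{Step 2: forgetting the flag.} Let $\bar b\in Y_h$ be the image of $b$. By \eqref{eq:monotone}, $w(b)\ll e^{-2\rho(\nu)}w(\bar b)$, where $\rho$ is half the sum of the positive roots. By Proposition~\ref{prop:base}, it is enough to show that the flags in question over a given $\bar b$ satisfy
\begin{equation}\label{eq:flags}
\sum e^{-2\rho(\nu)}\ll Z^{O(\delta)}.
\end{equation}
The fiber is the flag variety of $G$, with norms given up to bounded changes by an element of $G(\bA)$. By reduction theory we may take this element to be $k\in T(\bR)$ with all $\alpha_j(\log k)\ge-O(1)$. For the flag $\gamma$ we then have $\nu=-\mathsf H(\gamma k)+O(1)$, where $\mathsf H$ is the Iwasawa projection.

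Consider the Bruhat cell $\sigma U_\sigma$, for $\sigma\in W$. Conjugation by $k^{-1}$ keeps a compact fundamental domain for $U_\sigma(\bQ)\backslash U_\sigma(\bA)$ bounded. So the sum of $e^{-(\lambda+\rho)(\nu)}$ over the cell is bounded by a constant times the intertwining integral
\[
\int_{U_\sigma(\bA)}e^{(\lambda+\rho)(\mathsf H(\sigma uk))}\,du=c(\sigma,\lambda)\,e^{(\sigma^{-1}\lambda+\rho)(\log k)}.
\]
By the Gindikin--Karpelevich formula, this converges when $\langle\lambda,\beta^\vee\rangle>1$ for all $\beta>0$ with $\sigma^{-1}\beta<0$. Take $\lambda=-(1+\delta')\sigma\rho$ with $\delta'>0$ small. The condition holds, and the right side is $O(1)$. Finally, $\rho-\sigma\rho$ is a sum of distinct positive roots, and $\nu$ is dominant up to $\delta\ell$. So $2\rho(\nu)\ge(\lambda+\rho)(\nu)-O(\delta\ell)$, which gives \eqref{eq:flags}.
\end{proof}

\section{The cusp}\label{sec:cusp}

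Let $b\in Y^\circ$, and let $F$ be a point of one of the eight Grassmannians attached to its $L$-torsor. Call $F$ \df{special} if every cotangent vector at $F$ is the residue of a nilpotent Higgs field of $(b,F)$. This is a constructible condition.

\begin{lemma}\label{lem:special}
Each geometric point of $Y^\circ$ has finitely many special flags.
\end{lemma}

\begin{proof}
Otherwise there is a curve $F_s$ of special flags and, after a base change, a family of nilpotent Higgs fields $\phi_s$ with $\langle\Res\phi_s,\dot F_s\rangle\ne0$. The Jacobson--Morozov parabolic of $\phi_s$ extends to an equivariant parabolic reduction $P_s$ on $E$, and $\phi_s$ lies in its nilradical. The derivative $\dot P_s$ is a section of $\ad/\Lie P_s$. So $\langle\phi_s,\dot P_s\rangle$ is a $1$-form on $E$ whose only possible pole is at $o$, and its residue is $0$.

For general $s$, the pair $(F_s,P_s(o))$ stays in one $L$-orbit. Thus a single $\xi\in\Lie L$ induces both $\dot F_s$ and $\dot P_s(o)$. Then
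\[
\langle\Res\phi_s,\dot F_s\rangle=\langle\Res\phi_s,\xi\rangle=\Res\langle\phi_s,\dot P_s\rangle=0,
\]
a contradiction.
\end{proof}

For a split arithmetic point of $Y^\circ$, choose a rational Borel flag in the $L$-torsor which minimizes $\deg T_{Y_I/Y}$. Then $r_j\le O(1)$ for all $j\ne2$, since otherwise a move would lower this degree. Given $\eta>0$ and $Z$, call the point \df{cuspidal} if $r_j\le-\eta\log Z$ for some $j\ne2$.

\begin{proposition}\label{prop:cusp}
Fix a window in $Y$ and $\eta>0$. Consider the split points of $\cX^\circ(\bQ)$ with no rational special flag. At most $O(Z^{1-\eta/2})$ of them underlie a cuspidal arithmetic point with $t\le\log Z$.
\end{proposition}

\begin{proof}
Take such a point $(b,g)$, with $r_j\le-\eta\log Z$. Let $F$ be the image of the chosen flag in the $j$th Grassmannian, and let $V$ be the cotangent lattice of the Grassmannian at $F$. It is filtered by lines of degree at least $\eta\log Z-O(1)$. So it is spanned by vectors of length $O(Z^{-\eta})$, and $\nn(V)\asymp e^{\deg V}$. Every proper subspace $V'$ has $\nn(V')\ll Z^{-\eta}\nn(V)$: translate its short vectors by the multiples of a spanning vector outside $V'$.

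Divide a Higgs field of $(b,F)$ by the invariant differential of $E$. The coefficients of its characteristic polynomial then lie in fixed finite-dimensional spaces of functions on $E$. This gives $\Gamma$-invariant homogeneous polynomials on the conormal spaces, with bounded denominators on the lattice $N_{(b,F)}$. So all sufficiently short lattice vectors are nilpotent.

Let $M$ be the span of the lattice vectors of length at most $c$, for a small constant $c$. The polynomials vanish on a large grid in $M$, so $M$ consists of nilpotent fields. By Proposition~\ref{prop:gerbe}(a), $M\cap N_b=0$. Hence the residue map $M\to V$ is injective. It is not surjective, because $F$ is not special. Therefore
\[
\nn(N_{(b,F)})\ll\nn(M)\ll Z^{-\eta}e^{\deg V},\qquad\text{and so}\qquad w(b,F)\gg Z^{\eta-1}.
\]
The remaining root lines of the Borel flag have degree at most $O(1)$. By \eqref{eq:monotone}, the resulting point of $Y_I$ also has weight $\gg Z^{\eta-1}$.

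The highest root line of the flag in $\Lie L$ has degree $-\sum_{j\ne2}r_j+O(1)$. By Lemma~\ref{lem:liouville}, all $|r_i|\le A_0\log Z$ for large $Z$, with $A_0$ independent of the frame order, and the point is $(O(1),Z)$-bounded. Increasing the frame order changes our degrees by $O(1)$, so Proposition~\ref{prop:iwahori} applies. Letting $g$ vary in a translate of a fixed compact neighborhood of the identity, each point of $\cX^\circ(\bQ)$ under consideration contributes $\gg Z^{\eta-1}$ to its integral. Take $\epsilon=\eta/2$.
\end{proof}

Call a Selmer class \df{special} if the corresponding point has a rational special flag.

\begin{proposition}\label{prop:specialcount}
Summed over the $f\in\cF(X)$ with $J_f[3]$ irreducible, the number of special classes is at most $(e_a+o(1))\#\cF(X)$.
\end{proposition}

\begin{proof}
The special flags of $\kappa(f)$ form a finite set of bounded size, with actions of $J_f[3]$ and Galois. A rational special flag on the twist by $\sigma$ gives a Galois-stable $J_f[3]$-orbit in this set. The stabilizer of that orbit's points is Galois-stable, and it is proper by Proposition~\ref{prop:gerbe}(b), so it is trivial. The orbit is thus a torsor, and it determines $\sigma$. In particular each $f$ has $O(1)$ special classes, and we may discard any set of $f$ of density zero.

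By Hilbert irreducibility, for almost all $f$ these torsors are specializations of finitely many $J[3]$-torsors $\xi$ on a dense open subset of $B^\circ$. Suppose that $\xi$ is ramified along a divisor of $B^\circ$. For a positive density of primes $p$, a proportion $\gg1/p$ of the $f$ meet this divisor transversally modulo $p$ at a general point. Then $\xi_f$ is ramified at a prime of good reduction, so it is not a Selmer class. Since $\sum1/p$ diverges, $\xi_f$ is a Selmer class only for a set of $f$ of density zero. The remaining $\xi$ extend to $B^\circ$, and it suffices to show that $\#\rH^1(B^\circ,J[3])\le e_a$.

The fundamental group of $B^\circ(\mathbf C)$ is the braid group on six strands. Its generators $\sigma_1,\dots,\sigma_5$ act by the transvections in a chain of vanishing cycles. The subgroup $\langle\sigma_1,\dots,\sigma_4\rangle$ has a central element acting as $-1$, so it has no invariants and no $\rH^1$. A cocycle vanishing on this subgroup is determined by its value on $\sigma_5$. That value is fixed by $\sigma_1,\sigma_2,\sigma_3$, so it lies on a line. Thus the geometric $\rH^1$ has order at most $3$.

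The Kummer class of $\infty_+-\infty_-$ is geometrically nonzero. Indeed, the dual extension $\rH_1(C_f\setminus\{\infty_\pm\},\mathbf F_3)$ is spanned by vanishing cycles, so it has no trivial quotient. Galois acts on this class through the character of $\bQ(\sqrt a)$. The claim follows by inflation--restriction.
\end{proof}

\section{The main term}\label{sec:main}

We use the following theorem of Einsiedler, Margulis, Mohammadi and Venkatesh \cite[Theorem 1.5]{EMMV}. Let $\tilde S$ be a simply connected semisimple group over $\bQ$. Let $\iota\colon\tilde S\to G$ have finite kernel, with image geometrically maximal among connected proper subgroups. Let $k\in G(\bA)$, and let $\mathsf Y=\iota(\tilde S(\bQ)\backslash\tilde S(\bA))k$, with its invariant probability measure. Then, for $\Theta\in C_c^\infty(G(\bQ)\backslash G(\bA))$,
\begin{equation}\label{eq:emmv}
\Big|\int_{\mathsf Y}\Theta-\int_{G(\bQ)\backslash G(\bA)}\Theta\,\Big|\ll\vol(\mathsf Y)^{-\kappa_0}\,\mathcal S(\Theta).
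\end{equation}
The exponent $\kappa_0>0$ and the implied constant depend only on $G$. The number $\vol(\mathsf Y)^{-1}$ is the measure of the part of the acting group that lies in a fixed bounded neighborhood $\Omega_0$ of $1$. For $\Theta$ of fixed level, the Sobolev norm $\mathcal S(\Theta)$ is polynomially bounded in the height of the support and the size of boundedly many derivatives. We apply this when the image $S$ is a form of $L$, which is a maximal connected subgroup.

\begin{lemma}\label{lem:volume}
Let $Q$ be the product of the primes at which the Killing form is not unimodular on $\mathfrak s_p=\Lie S\cap\mathrm{Ad}(k_p)\Lie G(\bZ_p)$. Then $\vol(\mathsf Y)\gg Q^{1/3}$.
\end{lemma}

\begin{proof}
We must bound the Tamagawa measure of $\iota^{-1}(k\Omega_0k^{-1})$. By the product formula, we may compute it with the local volume forms defined by the Killing form. If $p$ is large and $\mathfrak s_p$ is unimodular, the local group preserves $\mathfrak s_p$ and so lies in a hyperspecial subgroup. Its volume is then at most $1+O(p^{-2})$. At any place, the conjugate of $S$ is a subvariety of $G$ of fixed degree, so it has bounded Hausdorff measure in $\Omega_0$. At $p\mid Q$, the Killing volume is at most $p^{-1/2}$ times the Hausdorff measure. The product is $\ll\prod_{p\mid Q}Cp^{-1/2}$.
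\end{proof}

\begin{lemma}\label{lem:cubic}
For $b\in Y^\circ$, the fiber $\bP^8\subset Y'$ over $b$ does not map into $Y_h\setminus Y_h^\circ$.
\end{lemma}

\begin{proof}
Otherwise a dense part of the fiber maps into a single non-open orbit. A nonzero conormal vector to this orbit is a nilpotent Higgs field, by Lemma~\ref{lem:football}(a). Its pullback kills the tangent space of the fiber, so it lies in $N_b$. This contradicts Proposition~\ref{prop:gerbe}(a).
\end{proof}

Fix a finite set $\Sigma\supset\Sigma_0$ and smooth norms on $K$ at the places of $\Sigma$. They define a measure $\mu$ on $Y(\bQ_\Sigma)$. Take nonnegative functions $\varphi\in C_c^\infty(Y(\bQ_\Sigma))$ and $\Phi\in C_c^\infty(\bR)$ with $\int\Phi=1$. Use the window $\operatorname{supp}\varphi\times\prod_{p\notin\Sigma}Y(\bZ_p)$, and put
\[
I(Z)=\int_{\Gamma(\bQ)\backslash\Gamma(\bA)}\sum_b\varphi(g_\Sigma^{-1}b)\,\Phi(t-\log Z)\,e^{-t}\,dg .
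\]
The sum is over the split, non-cuspidal arithmetic points with $b\in Y^\circ$. Write $\Pi_\Sigma=\prod_{p\in\Sigma}(1-1/p)$, and write $o_\Sigma(1)$ for a quantity which depends only on $\Sigma$ and tends to $0$ as $\Sigma$ grows.

\begin{proposition}\label{prop:main}
If $\eta$ is small enough, then
\[
\limsup_{Z\to\infty}I(Z)\le\frac{3e_a}{20}\,(1+o_\Sigma(1))\,\Pi_\Sigma\int\varphi\,d\mu .
\]
\end{proposition}

\begin{proof}
\emph{Step 1: adding a line.} On $Y'$ put $d=\deg\cO(D)$ and $m=\deg\cM$. Give $\det T_{Y'/Y}$ the norms of $\cM^{-3}$, so that its degree is $9h$ with $h=-m/3$. By \eqref{eq:K}, $t-20(d+m)$ is a smooth function of the $\Sigma$-component of the point.

Fix a nonnegative $\psi\in C_c^\infty(\bR)$ of integral $1$, and put $R=Z^{C\eta}$ with $C$ a large absolute constant. Over a non-cuspidal point, the fiber of $Y'$ is the projective space of a lattice whose successive minima have ratios $Z^{O(\eta)}$. Counting primitive vectors gives, uniformly,
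\[
\sum_{\text{lines}}e^{-9h}\psi(h-\log R)=(1+o(1))\,v(g_\Sigma^{-1}b)\,\Pi_\Sigma\prod_{p\notin\Sigma}(1-p^{-9}),
\]
where $v$ is the volume of the fiber over $\bQ_\Sigma$. By Lemma~\ref{lem:cubic}, the lines that map outside $Y_h^\circ$ lie on a hypersurface of bounded degree, and so can be omitted. Therefore
\begin{equation}\label{eq:Iprime}
\Pi_\Sigma\,I(Z)\le(1+o_\Sigma(1)+o(1))\,I'(Z).
\end{equation}
Here $I'(Z)$ is the corresponding integral over the pairs $(b,\text{line})$ which map to $Y_h^\circ$, with integrand
\[
(\varphi/v)\;\Phi(t-\log Z)\;\psi(h-\log R)\;e^{-\deg TY'}.
\]
On its support, $d=d_0+O(1)$, where $d_0=\frac1{20}\log Z+3\log R$.

\emph{Step 2: unfolding.} Group these pairs by their image in $Y_h^\circ(\bQ)$, and apply \eqref{eq:unfold} to each rational orbit. Only points $b_0$ whose $G$-torsor at $\infty$ is trivial can contribute, since $P$ has no nontrivial torsors. A trivialization embeds the stabilizer $S$ in $G$, and identifies the fiber of $Y'$ with $G/P$.

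For an adelic point $u=g_u^{-1}b_0$, choose $k_u\in G(\bA)$ carrying the translated trivialization into a fixed window of the $G$-torsor over $Y_h$. Replacing $g_u$ by $sg_u$ replaces $k_u$ by $sk_u$. At $p\notin\Sigma$ we allow all flags, which only increases the sum. The sum over the fiber is then at most $\Theta_u(sk_u)$, where
\[
\Theta_u(k)=\sum_{\gamma\in G(\bQ)/P(\bQ)}F_u(k^{-1}\gamma).
\]
The function $F_u$ is the integrand above, without the factor $e^{-\deg TY_h}$. It has fixed level and is supported where $m=-3\log R+O(1)$. Note that $d$ depends only on $u$.

A line of height $O(R)$ in a non-cuspidal lattice extends to a Borel flag with $\nu=O(\log R)$. So the pairs counted by $I'$ give points $sk_u$ of height $R^{O(1)}$ in $G(\bQ)\backslash G(\bA)$. We may therefore multiply $\Theta_u$ by a smooth cutoff $0\le\chi\le1$ equal to $1$ on that set. Then $\chi\Theta_u$ has supremum and Sobolev norm $R^{O(1)}$, uniformly in $u$.

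\emph{Step 3: the distribution of $d$.} Let $q$ be the canonical section of $\cO(D)$, so that $d=-\sum_v\log\|q(u_v)\|_v$. For a small $c>0$, for $\operatorname{Re}s\ge-c$ and for $p\notin\Sigma$,
\begin{equation}\label{eq:zeta}
\int_{Y_h(\bZ_p)}\|q\|_p^s\,d\mu_p=1+p^{-1-s}+O(p^{-1-c}).
\end{equation}
Indeed, the dense orbit contributes $1+O(p^{-2})$. The geometrically irreducible divisor $D^\circ$ contributes the second term, by Lang--Weil. The rest has measure $O(p^{-2})$, and we apply H\"older's inequality, using that $\int\|q\|_p^{-4c}$ is bounded for small $c$. The local integrals at $\Sigma$ also converge for $\operatorname{Re}s\ge-c$.

So the Euler product is $\zeta(s+1)$ times a bounded holomorphic function on a half-plane containing $0$. By Mellin inversion, as $d_0\to\infty$, smooth functions of $(u_\Sigma,d-d_0)$ integrate asymptotically against
\[
(1+o_\Sigma(1))\,\Pi_\Sigma\;d\mu_\Sigma\times(\text{Lebesgue measure}).
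\]
In particular, the $u$ with $d=d_0+O(1)$ have bounded measure.

Let $Q(u)$ be the product of the primes outside $\Sigma$ at which $u$ reduces into $D^\circ$. The estimates behind \eqref{eq:zeta} show that $e^{c(d-\log Q)}Q^{-c/4}$ is integrable. So the $u$ with $d=d_0+O(1)$ and $Q(u)\le e^{d_0/2}$ have measure $O(Z^{-c'})$, for some $c'>0$.

\emph{Step 4: equidistribution.} The Haar measure on $S(\bQ)\backslash S(\bA)$ is an average of orbit measures of the simply connected cover of $S$. If $Q(u)>e^{d_0/2}$, each of the resulting sets $\mathsf Y$ has volume at least a fixed power of $Z$, by Lemmas~\ref{lem:football}(d) and \ref{lem:volume}. So \eqref{eq:emmv} gives
\[
\int_{S(\bQ)\backslash S(\bA)}(\chi\Theta_u)(sk_u)\,ds\le\tau(S)\Big(\int_{G(\bQ)\backslash G(\bA)}\Theta_u+R^{O(1)}Z^{-c''}\Big)
\]
for some $c''>0$. For the other $u$ we use the supremum bound. Sum over rational orbits by \eqref{eq:tamagawa} and Lemma~\ref{lem:football}(b). If $\eta$ is small, all the errors are $o(1)$, and
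\[
I'(Z)\le e_a\int_{Y_h^\circ(\bA)}\int_{G(\bQ)\backslash G(\bA)}\Theta_u\,dk\,d\mu(u)+o(1).
\]

We have $\tau(G)=\tau(P)=1$, and $\varpi_2$ generates the characters of $P$. So the inner integral unfolds to an integral over $(G/P)(\bA)$, with convergence factors $1-1/p$, times Lebesgue measure in $m$. The fiberwise volume $v$ cancels on integrating over $Y'(\bQ_\Sigma)$. Step 3 now gives
\[
\limsup I'(Z)\le e_a(1+o_\Sigma(1))\,\Pi_\Sigma^2\int\varphi\,d\mu\;\iint\Phi\big(20(d+m)\big)\,\psi(-m/3)\,\mathrm{d}d\,\mathrm{d}m .
\]
The double integral is $3/20$, and we conclude by \eqref{eq:Iprime}.
\end{proof}

\section{Putting it all together}\label{sec:together}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We have $\#\cF(X)\sim32X^{20}/\zeta(20)$. Let $f\in\cF(X)$ have $J_f[3]$ irreducible, and let $\sigma\in\Sel_3(J_f)$ be non-special. The corresponding point $b\in\cX^\circ(\bQ)$ is split, by Proposition~\ref{prop:integral}(a) and the Hasse principle for the Brauer group. It has no nontrivial rational automorphisms, since $J_f[3](\bQ)=0$ and since an even $f$ has $J_f[3]$ reducible. Each such $b$ arises from exactly two pairs $(f,\sigma)$, lying over $f(x)$ and $f(-x)$. By Proposition~\ref{prop:specialcount}, it suffices to show that the number of these points is at most
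\begin{equation}\label{eq:goal}
(3e_a+o(1))\,16X^{20}/\zeta(20).
\end{equation}

Fix $\Sigma\supset\Sigma_0$. Choose a frame for each $b$ and, for $p\notin\Sigma$, an element $g_p$ giving the model of Proposition~\ref{prop:integral}(b). Then
\[
t=\sum_v\log\|\omega_f\|_v\le\sum_{v\in\Sigma}\log\|\omega_f\|_v .
\]

Suppose that a subset of our points satisfies $\int_{\Gamma(\bQ_\Sigma)}\varphi(g^{-1}b)\,dg\ge1$, and that $t\le t_0$ wherever the integrand is nonzero. Take $\Phi$ with small support, and integrate $Z\,I(Z)$ with respect to $\log Z$. By Proposition~\ref{prop:cusp}, only $o(e^{t_0})$ of the points are ever cuspidal, and by Lemma~\ref{lem:liouville} only finitely many have bounded $t$. So by Proposition~\ref{prop:main} the subset has size at most
\begin{equation}\label{eq:count}
\Big(\frac{3e_a}{20}(1+o_\Sigma(1))\,\Pi_\Sigma\int\varphi\,d\mu+o(1)\Big)e^{t_0}.
\end{equation}

Fix $\delta>0$. First consider the points with $|\Delta(f)|_p\ge\delta$ for all finite $p\in\Sigma$ and $|\Delta(f)|\ge\delta H(f)^{30}$. They lie over a compact subset of $[B^\circ/\bG_m](\bQ_\Sigma)$. On $Y^\circ$, use the invariant norms given by $\|\omega_f\|_p=1$ for minimal $f$ and $\|\omega_f\|_\infty=H(f)^{20}$, approximating the latter by a smooth norm. We may then take $t_0=20\log X$.

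Let $\mu_v^B$ be the measure of $[B^\circ/\bG_m](\bQ_v)$ for these norms. Computing the volume of the minimal $f$, and of the region $H(f)<1$, gives
\[
(1-1/p)\,\mu_p^B=1-p^{-20},\qquad\mu_\infty^B=10\cdot32 .
\]
Over each $f$, the soluble points counted with weight $1/\#\mathrm{Aut}$ have total mass
\[
\#(J_f(\bQ_v)/3)\,/\,\#J_f[3](\bQ_v)=|3|_v^{-2},
\]
and the product of these masses over $\Sigma$ is $1$. Solubility is locally constant. So a partition of unity gives a function $\varphi$ as required, supported in $Y^\circ(\bQ_\Sigma)$, with $\int\varphi\,d\mu\le(1+\delta)\prod_{v\in\Sigma}\mu_v^B$. Then \eqref{eq:count} is at most
\[
(3e_a+o(1))(1+\delta)(1+o_\Sigma(1))\,16X^{20}/\zeta(20).
\]

For the remaining points use fixed smooth norms. By Proposition~\ref{prop:integral}(c), applied at $\infty$ after rescaling $f$ to height $1$, they have representatives in a compact subset of $Y(\bQ_\Sigma)$, with $t\le20\log X+O(1)$. The compact set and the constant do not depend on $\delta$. As $\delta\to0$, these representatives lie in shrinking neighborhoods of the complement of $Y^\circ(\bQ_\Sigma)$, which is a null set. Translating by a fixed compact neighborhood of $1\in\Gamma(\bQ_\Sigma)$, we obtain functions $\varphi$ as required with $\int\varphi\,d\mu\to0$.

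Letting $X\to\infty$, then $\delta\to0$, and finally enlarging $\Sigma$, we obtain \eqref{eq:goal}.
\end{proof}

\section{Complements}\label{sec:complements}

\subsection{Ranks}

\begin{proof}[Proof of Corollary~\ref{cor:rank}]
The geometric monodromy on $J[3]$ is irreducible, so the $f$ with reducible $J_f[3]$ form a thin set. By the large sieve \cite[Chapter 13]{Se2}, this set has $O(X^{20-c})$ elements in $\cF(X)$ for some $c>0$. The usual bound from $2$-descent shows that each has rank $O(\log X)$. So these $f$ do not affect the average rank.

For the others, the rank $r$ satisfies $3^r\le\#\Sel_3(J_f)$. For all integers $r\ge0$ we have $6r-3\le3^r$ and $18r-27\le3^r$. Averaging the first inequality when $e_a=1$, and the second when $e_a=3$, gives $7/6$ and $13/6$. If $e_a=1$ and a proportion $\lambda$ of the curves have $r\ge2$, then $1+8\lambda\le4+o(1)$. So $\lambda\le3/8+o(1)$.
\end{proof}

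In particular, for non-square $a$, Chabauty's hypothesis that the rank is less than the genus holds for a set of curves of lower density at least $5/8$.

\subsection{The leading coefficient}
We used that $a$ is fixed in two places. It makes the relation among the nine degrees $r_i$ hold up to $O(1)$, which drives the reduction in \S\ref{sec:weights}. It also makes short Higgs fields nilpotent in \S\ref{sec:cusp}. Both statements acquire errors of size $\log|a|$ when $a$ varies. So the argument does not treat binary sextics ordered by their largest coefficient.

\end{document}
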